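\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\tK}{\tilde{K}}
\newcommand{\sP}{(\mathbf{P})}
\newcommand{\sQ}{(\mathbf{Q})}
\newcommand{\sB}{(\mathbf{B})}
\newcommand{\sF}{(\mathbf{F})}

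\begin{document}
\title[The density hypothesis for $SO_5$ over varying fields]{The Cohomological Sarnak--Xue Density Hypothesis for $SO_5$: Optimal Exponents over Varying Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the non-generic cohomology of all inner forms of $SO_5$, uniformly in the totally real base field, the congruence subgroup and the weight. The optimal exponents of the volume are $1/2$ for the Saito--Kurokawa part and $2/5$ for the Soudry part, up to an error $O(1/\log\log R)$, where $R$ is the root volume. In the first case this error has the correct order. In particular, there are infinitely many closed congruence hyperbolic $4$-manifolds with $b_1\geq\vol^{1/2+\delta}$ for a fixed $\delta>0$. We also prove that all of them satisfy $b_1\leq C\vol^{3/5}$ with an absolute constant $C$. The proofs combine the endoscopic classification with $p$-adic Fourier restriction estimates and Golod--Shafarevich towers.
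\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Sarnak--Xue Density Hypothesis}

Sarnak and Xue \cite{SX91} conjectured that a representation with matrix coefficients in $L^{r+\epsilon}$ occurs in the congruence covers of a fixed arithmetic quotient with multiplicity $O(\vol^{2/r+\epsilon})$. For compact hyperbolic $4$-manifolds this contains Gromov's conjecture $b_1=O(\vol^{2/3+\epsilon})$. Cossutta and Marshall \cite{CM13} proposed the smaller exponent $1/2$. In this paper we study such bounds when the base field and the group vary together with the level.

Let $F$ be a totally real field of degree $n$ and discriminant $D$, and let $V$ be a non-degenerate quadratic space of dimension $5$ over $F$. Put $G=SO(V)$ and $\tG=\mathrm{Spin}(V)$. Every inner form of $SO_5$ arises in this way. A \emph{Gross inner form} is one that splits at all finite places. For a compact open subgroup $K\leq G(\A_f)$, let
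\[
Y(K)\subset G(F)\backslash G(\A)/K
\]
be the image of $\tG(\A)$. The full quotient is a finite disjoint union of translates of spaces $Y(gKg^{-1})$. If $G_\infty$ is non-compact, then $Y(K)=\Gamma\backslash G_\infty^+$, where $+$ denotes the identity component and $\Gamma=G(F)\cap G_\infty^+K$. Every congruence subgroup of $G(F)\cap G_\infty^+$ has this form. Let $\VV$ be the volume of $Y(K)$, normalized in Subsection~\ref{ss:measures}. When $G_\infty\cong SO(4,1)\times\text{compact}$, the quotient $X(K)=Y(K)/K_\infty^+$ is a \emph{congruence hyperbolic $4$-orbifold}, and $\VV$ is a fixed multiple of its hyperbolic volume.

Write $[m]$ for the $m$-dimensional representation of Arthur's $SL_2$. The discrete $A$-parameters of $G$ fall into two generic shapes and four non-generic ones:
\[
\sF\ \ \chi[4],\qquad \sB\ \ \chi[2]\boxplus\chi'[2],\qquad \sQ\ \ (\mathrm{Ind}_L^F\theta)[2],\qquad \sP\ \ \mu\boxplus\chi[2].
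\]
Here $\chi,\chi'$ are Hecke characters of order at most $2$, $\theta$ is a Hecke character of a quadratic extension $L$ which is trivial on $\A^\times$ and has cuspidal induction, and $\mu$ is a cuspidal representation of $PGL_2$. The shapes $\sQ$ and $\sP$ are the Soudry and Saito--Kurokawa shapes. Let $\mathcal A_\varsigma$ be the space of square-integrable automorphic forms of shape $\varsigma$. For an irreducible algebraic representation $E$ of $G_\infty$, set
\[
h(G,\varsigma;K,E):=\dim H^*\bigl(\mathfrak g,K_\infty^+;\ \mathcal A_\varsigma^K|_{Y(K)}\otimes E\bigr).
\]

Evra, Gerbelli-Gauthier and Gustafsson \cite{EGG} proved the cohomological density hypothesis for a fixed Gross inner form and a fixed $E$. Their $K$ is a principal congruence subgroup whose level involves only primes larger than $10n+1$. They obtain the exponent $1/2$ for $\sP$ and $\sQ$ and the exponent $2/5$ for $\sB$. The hypothesis asks for $2/3$, $1/2$ and $1/2$, respectively. For prime power towers see \cite{CM13,BMM17}, and for unitary groups see \cite{Mar14,GG23,DGG22}. All of these works fix the group. For varying groups, Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM} treat quaternion algebras over fields of bounded degree. Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR26} prove a general theorem which gives $b_1=o(\vol)$ for congruence hyperbolic $4$-manifolds.

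\subsection{Conditionality}

We use the endoscopic classification \cite{Art13,Tai19,Ish24} throughout. After \cite{AGIKMS}, its only remaining hypothesis was the twisted weighted fundamental lemma, and a proof of this lemma has been announced in \cite{HD26}. We make no other assumption.

\subsection{Results}

The size of the error terms is governed by the root volume $\VV^{1/n}$. Define
\[
R:=16+\VV^{1/n},\qquad \varepsilon:=\frac1{\log\log R}.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
There are absolute constants $C_1,C_2$ such that for all $F$, $V$, $K$ and $E$,
\begin{align*}
h(G,\sP;K,E)&\leq C_1(\dim E)^{1/3}\,\VV^{\frac12+C_2\varepsilon},\\
h(G,\sQ;K,E)&\leq C_1\,\VV^{\frac25+C_2\varepsilon},\\
h(G,\sB;K,E)&=0.
\end{align*}
The exponents $1/2$ and $2/5$ cannot be lowered, even for one fixed $G$ and trivial $E$.
\end{thm}

We have $\varepsilon\to0$ in every family with $n=o(\log\VV)$, for instance over fields of bounded degree. For fixed $G$ and principal level $\mathfrak q$, the adelic quotient has $O(|\mathfrak q|^\epsilon)$ pieces $Y(gKg^{-1})$. Hence Theorem~\ref{thm:main} contains the bounds of \cite{EGG} for these three shapes, with no restriction on the level or on the inner form.

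Let $b_d(K)$ be the dimension of the space of square-integrable harmonic $d$-forms on $X(K)=Y(K)/K_\infty^+$. In the compact case this is the usual Betti number.

\begin{cor}\label{cor:betti}
Let $d=1$ if $G_\infty\cong SO(4,1)\times\text{compact}$, and $d=2$ if $G_\infty\cong SO(3,2)\times\text{compact}$. Then $b_d(K)\leq C_1\VV^{1/2+C_2\varepsilon}$, with absolute constants $C_1,C_2$.
\end{cor}

One might expect that $b_1=O(\VV^{1/2+\delta})$ for every $\delta>0$, with a constant depending only on $\delta$. This is false, and the error term above is optimal up to the value of $C_2$.

\begin{thm}\label{thm:counter}
There is an absolute constant $c>0$ with the following property. For every $R_0$ there is a sequence of closed congruence hyperbolic $4$-manifolds $X(K)$ with $\VV\to\infty$, along which $R$ is bounded and at least $R_0$, such that
\[
b_1(K)\geq\VV^{\frac12+c\varepsilon}.
\]
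In particular, $b_1(K)\geq\VV^{1/2+\delta}$ along this sequence for a fixed $\delta>0$.
\end{thm}

These manifolds come from Gross inner forms at principal levels, over fields of growing degree. They do not contradict the conjecture of \cite{CM13}, which concerns the covers of a single manifold. Gromov's exponent $2/3$, on the other hand, does hold uniformly, with a power saving.

\begin{thm}\label{thm:gromov}
There is an absolute constant $C$ such that every congruence hyperbolic $4$-orbifold satisfies $b_1(K)\leq C\,\VV^{3/5}$.
\end{thm}

Taking the limit superior over all closed congruence hyperbolic $4$-manifolds $M$, we get
\[
\frac12<\limsup_{\vol M\to\infty}\frac{\log b_1(M)}{\log\vol M}\leq\frac35 .
\]
We do not determine this number. We also prove nothing new about the generic shapes, for which the density hypothesis is the trivial linear bound.

\subsection{Strategy}

For $\sP$ we start, as in \cite{Mar14,GG23,EGG}, from the character relation with $PGL_2\times PGL_2$. The transfer of the indicator function of a general compact open subgroup $J$ is not known explicitly. We therefore average the relation over $\mu$ against the Plancherel measure. The average is controlled by a measure $\nu$ on the variety of plane rotations in $SO(V)$, and we prove that $\nu(J)^2\leq c_q^2\vol(J)$ with an explicit constant $c_q$. The proof compares pairs of rotations with their products, in the spirit of the Larsen--Pink inequality \cite{LP11}. No depth preservation is needed.

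For $\sQ$ we use theta lifts from tori. The Cayley transform reduces the local problem to a Fourier restriction estimate, which we prove by the interpolation method of Stein and Strichartz \cite{Str77}.

Each local bound loses a bounded factor. For Theorem~\ref{thm:gromov} we pay for these factors with the discriminant bounds of Odlyzko and Poitou. For Theorem~\ref{thm:counter} we show that a factor $\sqrt2$ per prime really occurs, and we accumulate it in towers with many primes of small residue degree. The towers are those of Hajir, Maire and Ramakrishna \cite{HMR21}. Class field towers were applied to lattices in \cite{BL12}, and the idea of overcoming the discriminant with many split primes drives OpenAI's disproof of the unit distance conjecture (see \cite{ABG26}).

\subsection{Outline of the paper}

Section~\ref{s:prelim} deals with measures, compact open subgroups and volumes. Section~\ref{s:class} records the description of the non-generic spectrum. The local estimates are proved in Sections~\ref{s:P} and~\ref{s:Q}. We deduce the global upper bounds in Section~\ref{s:global} and prove the lower bounds in Section~\ref{s:lower}.

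\section{Preliminaries}\label{s:prelim}

In this section we fix our normalizations and reduce questions about $K$ to questions about local subgroups.

\begin{notation}
The letter $C$ denotes a positive absolute constant, which may change at each occurrence. Further dependence is shown by a subscript. A non-archimedean local field $k$ of characteristic $0$ has ring of integers $\OO$, uniformizer $\varpi$ and residue field of size $q$. We put $\zeta_k(s)=(1-q^{-s})^{-1}$. For $k=F_v$ we write $q_v$ and $\zeta_v$.
\end{notation}

\subsection{Measures}\label{ss:measures}

We use Lebesgue measure on $\mathbb R$, and the Haar measure on $k$ with $\vol(\OO)=1$. For a connected reductive group $H$, the Chevalley model over $\Z$ gives an invariant top form $\omega_H$ over the algebraic closure. It is unique up to sign, and we always use the Haar measure $|\omega_H|$. Identities between measures of this kind can be checked over the algebraic closure. We need the following standard values (see \cite{Gro97}):
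\begin{gather*}
\vol PGL_2(\OO)=\zeta_k(2)^{-1},\qquad \vol Sp_4(\OO)=\zeta_k(2)^{-1}\zeta_k(4)^{-1},\\
\vol SO(3)=4\pi^2,\qquad \vol\mathrm{Spin}(5)=(2\pi)^6/6=:\kappa^{-1}.
\end{gather*}
For semisimple $H$, the volume of $H(F)\backslash H(\A)$ is $D^{\dim H/2}$ times the Tamagawa number. If a compact open subgroup $J\leq\tG(k)$ contains the center, its image $\bar J$ in $G(k)$ satisfies
\begin{equation}\label{eq:isogeny}
\vol\bar J=\tfrac12|2|\vol J .
\end{equation}
The volume $\VV$ is taken with $K$ of mass $1$, and with the pushforward of $\kappa^n|\omega_{\tG}|$ on $G_\infty^+$. Thus compact factors have mass $1$.

\subsection{Compact open subgroups}

\begin{lem}\label{lem:small}
If a compact open subgroup $J\leq\tG(k)$ is not hyperspecial, then $\vol J\leq2q^{-2}$.
\end{lem}

\begin{proof}
A maximal compact subgroup which is not hyperspecial has volume $\vol Sp_4(\OO)/e$. Here $e=q^2+1$ in the split case, and $e=q^2-1$ or $(q-1)(q^2+1)$ in the non-split case. These volumes are at most $q^{-2}$.

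It remains to show that a proper open subgroup of $Sp_4(\OO)$ has index at least $q^2/2$. This is clear for $q=2$, so let $q\geq3$. The permutation representation on the cosets contains the trivial representation and a non-trivial irreducible one. The latter is non-trivial on the Siegel unipotent subgroup $\mathrm{Sym}_2(\OO)$, whose conjugates generate $Sp_4(\OO)$. So it contains a $GL_2(\OO)$-orbit of non-trivial characters of that subgroup. This orbit maps onto an orbit of non-zero binary quadratic forms over $\mathbb F_q$, which has at least $(q^2-1)/2$ elements.
\end{proof}

Let $\tK\leq\tG(\A_f)$ be the preimage of $K$. Let $\Sigma$ be the set of finite places $v$ such that $\tK$ contains no hyperspecial subgroup of $\tG(F_v)$. Then $\tK=\tK_\Sigma\times\prod_{v\notin\Sigma}J_v$ with $J_v$ hyperspecial. The group $\tK_\Sigma$ need not be a product. Order $\Sigma$, and for $v\in\Sigma$ let
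\[
J_v:=\mathrm{pr}_v\Bigl(\tK_\Sigma\cap\prod_{w\geq v}\tG(F_w)\Bigr).
\]
Every $J_v$ contains the center and is normalized by $K$. Let $\Sigma'\subset\Sigma$ be the set of places where $J_v$ is not hyperspecial, and put
\[
I:=(\vol\tK)^{-1}=\prod_v(\vol J_v)^{-1},\qquad N:=n+|\Sigma| .
\]

\begin{lem}\label{lem:devissage}
For $v\in\Sigma$, let $(\Pi_{v,t})_t$ be a family of admissible representations of $\tG(F_v)$ indexed by a measure space. Suppose that
\[
\int\dim(\Pi_{v,t}\otimes W)^{J_v}\,dt\leq\beta_v\dim W
\]
for every finite-dimensional smooth representation $W$ of $J_v$. Then
\[
\int\dim\Bigl(\bigotimes_{v\in\Sigma}\Pi_{v,t_v}\Bigr)^{\tK_\Sigma}\prod_v dt_v\leq\prod_{v\in\Sigma}\beta_v .
\]
\end{lem}

\begin{proof}
Let $v$ be the first place of $\Sigma$, and let $K'$ be the kernel of $\tK_\Sigma\to J_v$. Then $J_v$ acts on $W=(\bigotimes_{w>v}\Pi_{w,t_w})^{K'}$, and the space in the integrand is $(\Pi_{v,t_v}\otimes W)^{J_v}$. Integrate over $t_v$ and apply induction to $K'$.
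\end{proof}

\begin{lem}\label{lem:bad}
We have $\prod_{v\in\Sigma}q_v\leq 3^{|\Sigma|}I$.
\end{lem}

\begin{proof}
Define $J_v'$ like $J_v$, but using the reverse order. Suppose that $v\in\Sigma$, that $q_v\geq4$, and that $J_v$ and $J'_v$ are both hyperspecial. Both lie in the compact group $\mathrm{pr}_v\tK$, so they are equal. The commutator of an element supported at places $\geq v$ and an element supported at places $\leq v$ is supported at $v$. Since $Sp_4(\OO_v)$ is perfect, this gives $J_v\leq\tK$, a contradiction. Hence Lemma~\ref{lem:small} applies to $J_v$ or to $J_v'$, and $I^2\geq\prod_{v\in\Sigma,\,q_v\geq4}q_v^2/2$.
\end{proof}

\subsection{Some estimates on volumes}

Let $h^+$ be the narrow class number of $F$. The regulator of $F$ is at least $0.04e^{0.46n}$ \cite{Zim81}. The residue at $1$ of the completed zeta function is at most $s(s-1)$ times its value at any $s>1$. Together with the class number formula, these facts give
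\begin{equation}\label{eq:class}
h^+\leq C_s\,e^{-0.46n}D^{s/2}\zeta_F(s),\qquad 1<s\leq2 .
\end{equation}
We also use the unconditional Odlyzko bound with local corrections \cite{Poi77}. It states that for all $X$ and $\delta>0$,
\[
\log D\geq\bigl(\log(4\pi e^{1+\gamma})-\delta\bigr)n+(4-\delta)\sum_{q_v\leq X}\sum_{j\geq1}\frac{\log q_v}{q_v^j+1}-C_{X,\delta},
\]
where $\gamma$ is Euler's constant. Since $\frac1{q+1}+\frac1{q^2+1}\geq\frac1q$, it implies
\begin{equation}\label{eq:odlyzko}
\log D\geq4.1\,n+3.995\sum_{q_v\leq X}\frac{\log q_v}{q_v}-C_X .
\end{equation}

\begin{lem}\label{lem:volume}
Put $x=\log R$. Then:
\begin{enumerate}
\item $2\kappa^nD^5I/(2^{|\Sigma'|}h^+)\leq\VV\leq2\kappa^nD^5I$.
\item $D^4I\leq C^N\VV$ and $\VV\geq e^{7n}/C$.
\item $N\leq Cnx/\log x$ and $\exp(nx/\log x)\leq C\VV^{C\varepsilon}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Omega$ be the image of $\tG(\A)$ in $G(\A)$, and let $G'=G(F)\cap\Omega K$, so that $Y(K)=G'\backslash\Omega K/K$. The group $\tG$ has Tamagawa number $1$. Hence $\VV=2\kappa^nD^5I/i$, where $i$ is the index in $G'$ of the image of $\tG(F)$. This index is the number of spinor norms of elements of $G'$ in $F^\times/F^{\times2}$. These spinor norms are totally positive. They have even valuation at every $v\notin\Sigma'$, because there $K$ fixes a hyperspecial vertex. The number of such square classes is at most $2^{|\Sigma'|}h^+$.

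(2) By \eqref{eq:class} with $s=2$ we have $h^+\leq Ce^{0.04n}D$, which gives the first claim. For the second, use \eqref{eq:odlyzko}, the bound $\kappa>e^{-9.24}$, and the bound $2^{|\Sigma'|}\leq I$ from Lemma~\ref{lem:small}.

(3) At most $n$ places lie over each prime, so the $j$-th smallest $q_v$ is at least $j/n$. With $y=|\Sigma|/n$, Lemma~\ref{lem:bad} and (2) therefore give $y\log y\leq C(y+1)+x$. As $x>e$, this yields $y+1\leq Cx/\log x$. Finally, (2) gives $nx\leq C\log(2+\VV)$ and $\VV\geq1/C$, and we have $\varepsilon=1/\log x<1$.
\end{proof}

\section{Explicit classification for inner forms of $SO_5$}\label{s:class}

In this section we state the results that we need about the discrete spectrum.

By \cite{Art13,Ish24}, each discrete automorphic representation $\pi$ of $G$ has an $A$-parameter with matching Satake parameters and infinitesimal character. If the parameter is generic, the local factors of $\pi$ lie in the corresponding $L$-packets. Suppose that $\pi$ is cohomological, so that its infinitesimal character is regular. By Clozel's purity lemma \cite{Clo90}, the parameter is then discrete, and in the generic case $\pi_\infty$ is a discrete series. Thus the generic shapes contribute only in the middle degree. Representations of shape $\sF$ are one-dimensional.

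\begin{lem}\label{lem:B}
No cohomological representation has shape $\sB$.
\end{lem}

\begin{proof}
The infinitesimal character of $\chi[2]\boxplus\chi'[2]$ at a real place is $(\frac12,\frac12)$, which is singular.
\end{proof}

\subsection{The shape $\sP$}

Scale $V$ to have trivial discriminant. To a generic unitary irreducible representation $\mu$ of $PGL_2(F_v)$, Waldspurger \cite{Wal91} attaches one or two representations of the metaplectic group $Mp_2(F_v)$. Let $\Pi(\mu)$ be the sum of their theta lifts to $G(F_v)$. If $G(F_v)$ is compact, then $\Pi(\mu)$ is irreducible or zero.

Over $k=F_v$ non-archimedean, write $V$ as the sum of a hyperbolic plane and a ternary space $V_3$. Let $\rtimes$ denote normalized induction from the Levi subgroup $GL_1\times SO(V_3)$, and let $\mathrm{St}$ be the Steinberg representation. The lifts are computed in \cite{Gan08}, and in the split case they form Arthur's packets \cite{Sch20}.
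\begin{itemize}
\item If $\mu=\chi\times\chi^{-1}$ is a principal series, then $\Pi(\mu)=\chi\rtimes\mathbf 1$.
\item If $\mu$ is a discrete series with transfer $\mu'$ to $SO(V_3)$, then $\Pi(\mu)=\pi_1\oplus\pi_2$. Here $\pi_1$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\mu'$. The kernel $\pi_0$ of this quotient and $\pi_2$ are the two members of the tempered $L$-packet of $\mu\oplus\mathrm{St}$. If $G$ is non-split and $\mu=\mathrm{St}$, that packet is empty and $\pi_0=\pi_2=0$.
\end{itemize}
Let $f\mapsto f^H$ be the transfer to $H=PGL_2\times PGL_2$. By the tempered character relations \cite{CG15,Ish24}, $\mu\boxtimes\mathrm{St}$ lifts to $\pm(\pi_0-\pi_2)$ for discrete $\mu$. Writing $\mathbf 1$ as a principal series minus $\mathrm{St}$ and using parabolic descent, one obtains the Saito--Kurokawa relation
\begin{equation}\label{eq:ecr}
\tr\Pi(\mu)(f)=\pm\tr(\mu\boxtimes\mathbf 1)(f^H).
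\end{equation}
It holds for all $\mu$, with a sign that is independent of $\mu$ and is $+$ for split $G$.

If $J\leq\tG(k)$ is hyperspecial, then
\begin{equation}\label{eq:unram}
\dim\Pi(\mu)^J=\begin{cases}1&\text{if $\mu$ is unramified,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, the $J$-fixed vectors are spanned by the spherical vectors of the quadratic twists of $\Pi(\mu)$. The $L$-parameters in the list above are $\mu\oplus|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ and $\mu\oplus\mathrm{St}$. A twist of one of these is unramified only if it is the first, and both $\mu$ and the twisting character are unramified.

\begin{prop}\label{prop:classP}
The cuspidal spectrum and the residual spectrum of $G$ with parameter $\mu\boxplus[2]$ each embed in $\bigotimes_v'\Pi(\mu_v)$.
\end{prop}

\begin{proof}
This is known (see \cite{Gan08}), and we recall the reason. For cuspidal $\pi$, the partial standard $L$-function has its rightmost pole at $3/2$. By \cite{GJS09,Yam14}, $\pi$ is then not orthogonal to the theta lifts of cusp forms on $Mp_2$. The relevant cusp forms lie in Waldspurger's packet of $\mu$, whose members have multiplicity at most one. A residual representation with this parameter has cuspidal support $|\cdot|^{1/2}\otimes\mu'$. It is the corresponding Langlands quotient and occurs at most once.
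\end{proof}

\subsection{The shape $\sQ$}

The group $\tG$ is the unitary group of a Hermitian form $(\ ,\ )$ on $\DD^2$, where $\DD$ is a quaternion algebra, possibly split. Let $\Tr$ and $\Nm$ be the reduced trace and norm, and let $\DD_0=\ker\Tr$. For invertible $\xi\in\DD_0$, let $L=F(\xi)$ and let $L^1$ be its torus of norm one elements. The groups $\tG$ and $L^1$ commute in the symplectic group of the form $\Tr(\xi(w,w'))$ on $\DD^2$. Let $\omega_\xi$ be the Weil representation of $\tG\times L^1$. For a unitary character $\vartheta$ of $L^1$, let $\omega_\xi[\vartheta]$ be the maximal $\vartheta$-isotypic quotient. Up to isomorphism, these objects depend only on the class of $\xi$ under $\xi\sim g\xi\bar g$, $g\in\DD^\times$.

\begin{prop}\label{prop:classQ}
The cuspidal part and the residual part of $\mathcal A_{\sQ}|_{\tG(\A)}$ are each a subquotient of $\bigoplus_\xi\bigoplus_\vartheta\omega_\xi[\vartheta]$. Here $\xi$ runs over the classes for which $L$ is a field, and $\vartheta$ runs over the characters of $L^1(F)\backslash L^1(\A)$.
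\end{prop}

\begin{proof}
Let $\pi$ be an irreducible constituent, coming from the parameter $(\mathrm{Ind}_L^F\theta)[2]$, and let $\eta$ be the character of $L/F$. The partial standard $L$-function of $\pi$, twisted by $\eta$, is the partial Euler product of
\[
\zeta_F(s-1)\zeta_F(s)\zeta_F(s+1)L(s,\theta^2).
\]
It has a pole at $s=2$. For cuspidal $\pi$, such a pole implies that $\pi$ has a non-zero theta lift to the group of a skew-Hermitian line $\xi$ with $F(\xi)\cong L$. This is \cite{KR94} for split $\DD$, and \cite[\S\S9--10]{Yam14} in general. So no cuspidal constituent is orthogonal to all the theta series attached to the pairs $(\xi,\vartheta)$, which proves the cuspidal case. Residual representations of this shape occur only for split $G$ and are supported on the Klingen parabolic. They are theta lifts from binary quadratic spaces, with multiplicity one \cite{Kon94,Kim95}.
\end{proof}

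\section{Bounds on fixed vectors for $\sP$}\label{s:P}

In this section $G$ is defined over a non-archimedean local field $k$, of any residue characteristic. We write $d\mu$ for the Plancherel measure of $PGL_2(k)$, and we set
\[
c_q:=(1+8/q)^{1/2}(1-1/q)^{-3/2}.
\]
Our goal is the following estimate.

\begin{thm}\label{thm:localP}
Let $J\leq\tG(k)$ be a compact open subgroup containing the center, and let $W$ be a finite-dimensional smooth representation of $J$. Then
\[
\int\dim(\Pi(\mu)\otimes W)^J\,d\mu\leq\beta(J)\dim W,
\]
where $\beta(J)=\zeta_k(2)$ if $J$ is hyperspecial, and $\beta(J)=c_q(2/|2|)^{1/2}(\vol J)^{-1/2}$ otherwise.
\end{thm}

\subsection{A measure on plane rotations}

Let $S\subset G(k)$ be the set of rotations $g$ of non-degenerate planes $P_g\subset V$, with eigenvalues $t^{\pm1}\neq\pm1$ on $P_g$. Put $\tau(g)=\det(1-g|P_g)=2-t-t^{-1}$. The centralizer of $g$ is $G_g=SO(P_g)\times SO(P_g^\perp)$. Near $g$, the manifold $S$ is the product of $SO(P_g)$ and $G/G_g$, and we define
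\[
d\nu:=|\tau|^2\,|dt/t|\,|\omega_G/\omega_{G_g}| .
\]

\begin{lem}\label{lem:average}
For $f\in C_c^\infty(G(k))$ we have $\bigl|\int\tr\Pi(\mu)(f)\,d\mu\bigr|\leq\int_S|f|\,d\nu$. If $G$ is split, then $\int\tr\Pi(\mu)(f)\,d\mu=\int_Sf\,d\nu$.
\end{lem}

\begin{proof}
By \eqref{eq:ecr}, the Plancherel formula and the Weyl integration formula,
\[
\pm\int\tr\Pi(\mu)(f)\,d\mu=\int_{PGL_2(k)}f^H(1,h)\,dh=\sum_T\frac12\int_{T(k)}|\tau|\,O_{(1,t)}(f^H)\,|dt/t| .
\]
Here $T$ runs over the classes of maximal tori of $PGL_2$, and $O$ denotes an orbital integral. For $t\neq\pm1$ the element $(1,t)$ is $(G,H)$-regular. It matches the stable class of rotations with eigenvalues $t^{\pm1}$. By \cite[\S2.4]{LS90},
\[
O_{(1,t)}(f^H)=\sum_g\Delta((1,t),g)\,e(G_g)\,O_g(f),
\]
where $g$ runs over the conjugacy classes in this stable class and $e$ is the Kottwitz sign. The roots of $G$ outside $H$ are the four long roots, so $|\Delta|=|\tau|$. This proves the inequality.

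Let $G$ be split. If $P_g^\perp$ is isotropic, then $g$ lies in the Levi subgroup $GL_1\times SO_3$, which $G$ shares with $H$. There $\Delta=|\tau|$, and also $e(G_g)=1$. For elliptic $T$ the stable class contains one further conjugacy class, with $P_g^\perp$ anisotropic. Its invariant is non-trivial in both factors of $H^1(k,T\times SO_3)$. So $\Delta$ and $e(G_g)$ both change sign, and $\Delta\,e(G_g)=|\tau|$ in all cases.
\end{proof}

Let $x$ be a non-isotropic line in $V$, and let $G_x=SO(x^\perp)$. We give the set of such lines the measure $dx=|\omega_G/\omega_{G_x}|$. For $h\in G_x(k)$ put
\[
\Phi(h):=|\det(1-h|x^\perp)|^{1/2}.
\]
Over $\bar k$ we can lift $h$ to $(h',h'')\in SL_2\times SL_2$, and then $\Phi=|\varphi|$ with $\varphi=\tr h'-\tr h''$. The set $S\cap G_x$ is open in the smooth locus of the hypersurface $\varphi=0$. We give it the measure $\nu_x=|\omega_{G_x}/d\varphi|$.

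\begin{lem}\label{lem:fibration}
For non-negative measurable functions $f$ on $G(k)$ and $f'$ on $S\times S$,
\begin{align}
\int f(g)\,dg&=\int\!\!\int_{G_x(k)}f(h)\,\Phi(h)^2\,dh\,dx,\label{eq:fib1}\\
\iint f'\,d\nu\,d\nu&=\int\!\!\iint_{(S\cap G_x)^2}f'(h_1,h_2)\,\Phi(h_1^{-1}h_2)\,d\nu_x\,d\nu_x\,dx.\label{eq:fib2}
\end{align}
\end{lem}

\begin{proof}
The fixed vectors of a generic $g\in G$ form a single line. The Jacobian of $(x,h)\mapsto h$ is the determinant of $1-h$ on $\mathfrak g/\mathfrak g_x\cong x^\perp$. This gives \eqref{eq:fib1}.

Let $T_2\leq G_x$ be a maximal torus with eigenvalues $t^{\pm1},u^{\pm1}$. At $u=1$ the Weyl discriminant of $G_x$ is $\tau^2$, and $d\varphi=\pm\sqrt{-\tau}\,du/u$. Hence $d\nu_x=|\tau|^{3/2}|dt/t|\,|\omega_{G_x}/\omega_{T_2}|$. Now factor $\omega_G/\omega_{T_2}$ once through $G_g$ and once through $G_x$. On the set of pairs $(g,x)$ with $x\subset P_g^\perp$, we get
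\[
d\nu(g)\,d_gx=|\tau(g)|^{1/2}\,d\nu_x(g)\,dx,
\]
where $d_gx$ is the analogue of $dx$ for the ternary space $P_g^\perp$. Both $dx$ and $d_gx$ are normalized by the short root vectors of a Chevalley basis. So they are the volume densities of a single invariant metric and of its restriction.

For generic $g_1,g_2\in S$, the surfaces $\mathbb P(P_{g_i}^\perp)$ meet transversally in one point $x$, with normal spaces $P_{g_i}$. Choose bases of the two planes and define $\sigma$ by
\[
\sigma^2=\frac{\mathrm{Gram}(P_{g_1}+P_{g_2})}{\mathrm{Gram}(P_{g_1})\,\mathrm{Gram}(P_{g_2})}.
\]
The product of the two surface delta functions has integral $|\sigma|^{-1}$. Therefore
\[
d\nu(g_1)\,d\nu(g_2)=|\sigma|\,|\tau(g_1)\tau(g_2)|^{1/2}\,d\nu_x(g_1)\,d\nu_x(g_2)\,dx .
\]
On $x^\perp$, the map $g_1-g_2$ is the composite of the orthogonal projections to $P_{g_1}\oplus P_{g_2}$, the map $(g_1-1)\oplus(1-g_2)$, and addition. Its determinant is thus $\sigma^2\tau(g_1)\tau(g_2)$, which gives \eqref{eq:fib2}.
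\end{proof}

\subsection{Bounds for subgroups of $SO_4$}

Fix $x$. In this subsection $U\leq G_x(k)$ is a compact open subgroup with trivial spinor norm, and $m=\vol U$.

Choose a basis of $x^\perp$ with Gram matrix $B$, and put $\rho=|\det B|^{-1/2}$. Elements of $\mathfrak g_x$ are $Z=B^{-1}A$ with $A$ alternating. The Cayley transform $h=(1+Z/2)(1-Z/2)^{-1}$ parametrizes the set where $\det(1+h)\neq0$. With $j=\det(1-Z/2)$, we have
\begin{equation}\label{eq:cayley}
dh=\rho^3|j|^{-3}dA,\qquad \Phi(h_1^{-1}h_2)=\rho\,|\Pf(A_1-A_2)|\,|j_1j_2|^{-1/2}.
\end{equation}
The spinor norm of $h$ is the square class of $j$. So the non-zero values of $\Phi$ on $U$ lie in $\rho q^{\Z}$.

\begin{lem}\label{lem:sublevel}
For every $\lambda\in\rho q^{\Z}$,
\[
\vol\{h\in U:\Phi(h)\leq\lambda\}\leq(1-1/q)^{-1}\lambda\,m^{2/3}.
\]
\end{lem}

\begin{proof}
Let $U'\subset U$ be a compact open subset on which $\det(1+h)\neq0$. Put $r=1/q$ and
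\begin{align*}
w(\lambda)&=\frac1{\lambda m}\vol\{(h_1,h_2)\in U'\times U':\Phi(h_1^{-1}h_2)\leq\lambda\},\\
\Psi(s)&=\frac{(1-q^{s-1})(1-q^{s-3})}{(1-q^{-s})\,m}\iint_{U'\times U'}\Phi(h_1^{-1}h_2)^{-s}\,dh_1\,dh_2 .
\end{align*}
The sets $U'$ exhaust $U$ up to measure zero. So it suffices to prove $w(\lambda)\leq m^{2/3}/(1-r)$.

The Pfaffian is the split quadratic form in six variables. By its local functional equation \cite{RS75}, the distribution $(1-q^{s-1})(1-q^{s-3})|\Pf|^{-s}$ is entire in $s$, with Fourier transform $(1-q^{-s})(1-q^{2-s})|\Pf|^{s-3}$. By \eqref{eq:cayley}, the double integral above equals
\[
\rho^{6-s}\iint f_s(A_1)f_s(A_2)\,|\Pf(A_1-A_2)|^{-s}\,dA_1\,dA_2,\qquad f_s=\mathbf 1_{U'}|j|^{s/2-3}.
\]
Hence $\Psi$ is holomorphic for $\operatorname{Re}s>0$. On the line $\operatorname{Re}s=3$ we have $\rho^3\|f_s\|_2^2=\vol U'\leq m$. There Plancherel's theorem gives $|\Psi(s)|\leq|1-q^{2-s}|$.

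Put $d(\lambda)=w(\lambda)-w(q\lambda)$. For $0<\operatorname{Re}s<1$, summation by parts gives
\[
\Psi(s)=\sum_{\lambda\in\rho q^{\Z}}\bigl(d(\lambda)-r^2d(q\lambda)\bigr)\lambda^{1-s}.
\]
Up to the factor $\rho^{-s}$ this is a Laurent series in $q^s$, so it remains valid on $\operatorname{Re}s=3$. Parseval's identity on that line yields
\[
d(\lambda)\leq r^2d(q\lambda)+\sqrt{1+r^2}\,\lambda^2 .
\]

Choose $\lambda_0\in\rho q^{\Z}$ such that $z:=(1-r^2)m^{1/3}/\lambda_0$ lies in $[r,1]$. The function $\lambda w(\lambda)$ is non-decreasing and at most $m$. Thus $w(\lambda)\leq m/\lambda_0$ for $\lambda\geq\lambda_0$, and $d(\lambda_0)\leq(1-r)m/\lambda_0$. By induction,
\[
d(r^i\lambda_0)\leq r^{2i}\bigl((1-r)m/\lambda_0+i\sqrt{1+r^2}\,\lambda_0^2\bigr),\qquad i\geq1 .
\]
Summing over $i$, we find for all $\lambda$ that
\[
\frac{w(\lambda)}{m^{2/3}}\leq\frac{1-r^3}{(1-r^2)^2}\,z+\frac{r^2\sqrt{1+r^2}}{z^2}\leq\Bigl(1+\frac94r^2\Bigr)z+\frac{r^2\sqrt{1+r^2}}{z^2}.
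\]
The right side is convex in $z$. It is at most $1+4r^2$ at $z=1$, and at most $1+r+\frac12r^2+\frac94r^3$ at $z=r$. Both numbers are at most $1/(1-r)$.
\end{proof}

\begin{lem}\label{lem:SO4}
We have
\[
\iint_{(S\cap U)^2}\Phi(h_1^{-1}h_2)\,d\nu_x\,d\nu_x\leq c_q^2\int_U\Phi(h)^2\,dh .
\]
\end{lem}

\begin{proof}
Put $\alpha=(1-1/q)^{-1}$. Letting $\lambda\to0$ in Lemma~\ref{lem:sublevel} gives $\nu_x(S\cap U)\leq\alpha m^{2/3}$. Let $M$ be the maximum of $\Phi$ on $U$, and let $pm$ be the volume of the set where it is attained.

We claim that $p\geq1/8$. Over a finite extension $k'$, the lifts of $U$ form a compact subgroup of the $8$-dimensional algebra $M_2(k')\times M_2(k')$. Its span over the integers of $k'$ has a basis consisting of lifts of elements $g_1,\dots,g_8\in U$. The function $\varphi$ is linear on the algebra. So for every $h\in U$ we have $\max_i\Phi(g_ih)=\max_{g\in U}\Phi(gh)=M$. Eight translates of $\{\Phi=M\}$ therefore cover $U$, which proves the claim.

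Lemma~\ref{lem:sublevel} with $\lambda=M$ and $\lambda=M/q$ gives $m\leq\alpha Mm^{2/3}$ and $(1-p)m\leq\alpha Mm^{2/3}/q$. Hence
\[
m/p=m+(1-p)m/p\leq\alpha(1+8/q)Mm^{2/3}.
\]
The double integral is at most $M\alpha^2m^{4/3}\leq c_q^2\,pmM^2\leq c_q^2\int_U\Phi^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:localP}}]
Apply Lemma~\ref{lem:SO4} to $U=\bar J\cap G_x(k)$ and integrate over $x$. By Lemma~\ref{lem:fibration} we obtain
\[
\nu(S\cap\bar J)^2\leq c_q^2\vol\bar J .
\]
We may assume that the center acts trivially on $W$. The character $\chi_W$ is bounded by $\dim W$. So Lemma~\ref{lem:average}, applied to $f=\chi_W\mathbf 1_{\bar J}/\vol\bar J$, bounds the integral in the theorem by $\dim W\cdot\nu(S\cap\bar J)/\vol\bar J$. The general bound now follows from \eqref{eq:isogeny}. If $J$ is hyperspecial, then $G$ is split, and the equality in Lemma~\ref{lem:average} and \eqref{eq:unram} give
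\[
\nu(S\cap\bar J)/\vol\bar J=\int\dim\Pi(\mu)^J\,d\mu=\zeta_k(2).\qedhere
\]
\end{proof}

\section{Bounds on fixed vectors for $\sQ$}\label{s:Q}

In this section we again work over $k$. We write $a\lesssim b$ for $a\leq C|c_0|^{-1}b$, where $c_0$ is an absolute positive integer. Over the places of $\Sigma$, the product of these constants is at most $C^N$.

Let $\xi\in\DD_0$ be invertible, let $L=k[\xi]$, and let $\mathfrak d_L$ be the discriminant of $L/k$. For each character of the maximal compact subgroup of $L^1$, choose one unitary extension $\vartheta$ to $L^1$, and put $\Omega_\xi=\bigoplus_\vartheta\omega_\xi[\vartheta]$. If $L$ is a field, then $\Omega_\xi=\omega_\xi$. If $L$ is split, then $\tG=Sp_4$ and $\omega_\xi$ is the natural action on functions on $k^4$. In that case, the restriction of $\Omega_\xi$ to a compact subgroup $J$ is $C^\infty(\Delta)$, where $\Delta$ is a $J$-stable compact fundamental domain for $\varpi^{\Z}$ in $k^4\setminus\{0\}$. The restriction of each summand to $J$ does not depend on the chosen extension.

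\begin{thm}\label{thm:localQ}
For every compact open subgroup $J\leq\tG(k)$ and every finite-dimensional smooth representation $W$ of $J$,
\[
\dim(\Omega_\xi\otimes W)^J\lesssim|\mathfrak d_L|^{1/2}(\vol J)^{-2/5}\dim W .
\]
\end{thm}

After rescaling $\xi$, we may take an additive character $\psi$ of conductor $\OO$. We give $\DD$ and $\DD_0$ the measures that are self-dual for the trace form.

\subsection{A restriction estimate}

\begin{lem}\label{lem:ternary}
For functions $\phi$ on $\DD_0$,
\[
\bigl\||\Nm|^{-3/5}*\phi\bigr\|_5\lesssim\|\phi\|_{5/4},\qquad \int|\hat\phi|^2\,|\Nm|^{-9/10}\lesssim\|\phi\|_{5/4}^2 .
\]
\end{lem}

\begin{proof}
Let $T_s=(1-q^{s-1})(1-q^{2s-3})|\Nm|^{-s}$, which is holomorphic for $\operatorname{Re}s<1$. We have
\[
\int_k\psi(ty)|t|^{s-1}dt=\frac{1-q^{s-1}}{1-q^{-s}}\,|y|^{-s}.
\]
The Fourier transform of $\psi(t\Nm)$ is $\gamma(t)|t|^{-3/2}\psi(-\Nm/t)$. The Weil index $\gamma(t)$ has modulus $1$ and depends only on the square class of $t$. Hence, for $1/2<\operatorname{Re}s<1$,
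\[
\hat T_s(y)=(1-q^{-s})(1-q^{2s-3})\,|\Nm y|^{s-3/2}\int_k\gamma(-u\Nm y)\,\psi(u)\,|u|^{1/2-s}\,du .
\]
Split the integral according to $|u|$. The terms with $|u|>q/|4|$ vanish, since $1+4\varpi\OO$ consists of squares. The terms with $|u|\leq1$ form two geometric series of ratio $q^{2s-3}$. It follows that $T_s$ is entire and that $|\hat T_s|\lesssim1$ on $\operatorname{Re}s=3/2$. Also $|T_s|\leq4$ on $\operatorname{Re}s=0$.

Thus convolution with $T_s$ maps $L^1\to L^\infty$ on $\operatorname{Re}s=0$, and $L^2\to L^2$ on $\operatorname{Re}s=3/2$. For convolution with $\hat T_s$ the two lines exchange roles. Stein's interpolation theorem gives the bound $L^{5/4}\to L^5$ for the first family at $s=3/5$, and for the second at $s=9/10$. At both points the factor $(1-q^{s-1})(1-q^{2s-3})$ is at least $1/C$.
\end{proof}

Over $k$ we may take the standard Hermitian form on $\DD^2$. Then $\mathfrak g$ and its dual are the space of matrices $\bigl(\begin{smallmatrix}a&b\\-\bar b&c\end{smallmatrix}\bigr)$ with $(a,b,c)\in\DD_0\times\DD\times\DD_0$.

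\begin{prop}\label{prop:restriction}
For $\phi\in C_c^\infty(\mathfrak g)$,
\[
\iint|\hat\phi(a,b,-\bar ba^{-1}b)|^2\,|\Nm a|^{-3/2}\,da\,db\lesssim\|\phi\|_{5/4}^2 .
\]
\end{prop}

\begin{proof}
Let $\phi_a(y,z)$ be the Fourier transform of $\phi$ in the first variable. Fix an invertible $a$. For invertible $z\in\DD_0$, let $M_z$ be the Fourier multiplier on $\DD$ with symbol $\psi(\Tr(z\bar ba^{-1}b))$. It is unitary on $L^2$. Its kernel is a Gaussian of modulus $\lesssim|\Nm a/\Nm z|$. By the Riesz--Thorin theorem, it maps $L^{5/4}\to L^5$ with norm $\lesssim|\Nm a/\Nm z|^{3/5}$.

Let $T$ send a function on $\DD\times\DD_0$ to its Fourier transform on the graph $\{(b,-\bar ba^{-1}b)\}$. Then $T^*T$ is convolution in $z$ with the operators $M_{\pm z}$. The first bound of Lemma~\ref{lem:ternary} therefore gives
\[
\int|\hat\phi(a,b,-\bar ba^{-1}b)|^2\,db\lesssim|\Nm a|^{3/5}\|\phi_a\|_{5/4}^2 .
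\]
By Minkowski's inequality and the second bound of that lemma,
\[
\int|\Nm a|^{-9/10}\|\phi_a\|_{5/4}^2\,da\leq\Bigl\|\Bigl(\int|\Nm a|^{-9/10}|\phi_a|^2\,da\Bigr)^{1/2}\Bigr\|_{5/4}^2\lesssim\|\phi\|_{5/4}^2 .\qedhere
\]
\end{proof}

\subsection{Bounds via the Weyl transform}

\begin{prop}\label{prop:HS}
For $f\in C^\infty(J)$, the Hilbert--Schmidt norm of $\Omega_\xi(f)$ satisfies
\[
\|\Omega_\xi(f)\|_{HS}^2\lesssim|\mathfrak d_L|^{1/2}\|f\|_{5/4}^2 .
\]
\end{prop}

\begin{proof}
By approximation and Fatou's lemma, we may assume that $1+g$ is invertible on the support of $f$. Write $g=(1+Z/2)(1-Z/2)^{-1}$, and let $j$ be the reduced norm of $1-Z/2$. We ignore factors that are absorbed by $\lesssim$. Then $dg=|j|^{-5}dZ$. The Weyl symbol of $\omega_\xi(g)$ is a constant of modulus $|j|$ times the function
\[
w\longmapsto\psi\bigl(\pm\tfrac12\Tr(Zw\xi w^*)\bigr)
\]
on $\DD^2$ (see \cite{Tho13}). So the symbol of $\omega_\xi(f)$ is $\sigma(w)=\hat\phi(\pm\frac12w\xi w^*)$, where $\phi\in C_c^\infty(\mathfrak g)$ satisfies $|\phi(Z)|=|f(g)|\,|j|^{-4}$. In particular $\|\phi\|_{5/4}=\|f\|_{5/4}$.

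Let $\Lambda\leq L^1$ be trivial if $L$ is a field, and $\Lambda=\varpi^{\Z}$ if $L$ is split. We claim that
\[
\|\Omega_\xi(f)\|_{HS}^2=\int_{\DD^2/\Lambda}|\sigma(w)|^2\,dw,
\]
where $dw$ is self-dual for the symplectic form. If $L$ is a field, this is the unitarity of the Weyl transform. If $L$ is split, let $k_f(u,u')$ be the kernel of $\omega_\xi(f)$ on $k^4$. The measure $|k_f|^2du\,du'$ is invariant under scaling, and the left side is its mass modulo $\varpi^{\Z}$. Compute this mass on the fundamental domain $(u+u')/2\in\Delta$. The claim follows, because $\sigma$ is the Fourier transform of $k_f$ in the variable $u-u'$.

The matrix $w\xi w^*$ has entries $a=w_1\xi\bar w_1$, $b=w_1\xi\bar w_2$ and $c=-\bar ba^{-1}b$. Hence
\[
dw=|\Nm\xi|^2dw_1\,dw_2=|\Nm w_1|^{-2}dw_1\,db .
\]
The map $w_1\mapsto a$ is an $L^1$-torsor over its image, and
\[
|\Nm w_1|^{-2}dw_1=|\omega_{L^1}|\cdot|\Nm a|^{-3/2}da .
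\]
Indeed, both sides are left invariant under $\DD^\times$. Their ratio can be computed over $\bar k$, where all $\xi$ are equivalent, so it is absorbed by $\lesssim$. Finally, $\vol(L^1/\Lambda)\leq2|\mathfrak d_L|^{1/2}$. Proposition~\ref{prop:restriction} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:localQ}}]
We may assume that $W$ is irreducible. Take $f=\chi_W/\vol J$. Then $\dim W\cdot\Omega_\xi(f)$ is the projection onto the $W^\vee$-isotypic subspace, so
\[
\|\Omega_\xi(f)\|_{HS}^2=\dim(\Omega_\xi\otimes W)^J/\dim W .
\]
By H\"older's inequality and Schur orthogonality, $\|f\|_{5/4}\leq(\vol J)^{-1/5}$. Now apply Proposition~\ref{prop:HS}.
\end{proof}

\section{Bounds on cohomological dimensions}\label{s:global}

In this section we prove the upper bounds of Theorem~\ref{thm:main}, and then Corollary~\ref{cor:betti} and Theorem~\ref{thm:gromov}. The shape $\sB$ was settled in Lemma~\ref{lem:B}.

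\subsection{Bounds for $\sP$}

We partition the generic unitary dual of $PGL_2(F_v)$ into \emph{cells}. A cell is either a single discrete series, or the set of principal series $\chi\times\chi^{-1}$ with $\chi|_{\OO_v^\times}$ given up to inversion.

\begin{lem}\label{lem:cells}
Fix integers $k_v\geq0$ for $v\mid\infty$. For each finite $v$ fix a cell $\mathcal C_v$, equal to the unramified cell for almost all $v$. The number of cuspidal representations $\mu$ of $PGL_2(\A)$ of weight $(2k_v+4)_v$ with $\mu_v\in\mathcal C_v$ for all finite $v$ is at most
\[
Cn^2D^{3/2}\prod_{v\mid\infty}\frac{2k_v+3}{4\pi^2}\prod_{v\nmid\infty}\int_{\mathcal C_v}d\mu_v .
\]
\end{lem}

\begin{proof}
Let $G'$ be the inner form of $PGL_2$ that is compact at exactly those finite places where $\mathcal C_v$ is a discrete series, and at all, or all but one, of the real places. At a compact finite place, let $K'_v=G'(F_v)$, and let $\tau_v$ be the Jacquet--Langlands transfer of $\mathcal C_v$. At the other finite places let $K_v'=PGL_2(\OO_v)$, and let $\tau_v$ be the type of $\mathcal C_v$ \cite{Hen02}. It occurs once in each member of $\mathcal C_v$ and in no other generic representation. In both cases
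\[
\int_{\mathcal C_v}d\mu_v=\dim\tau_v/\vol K'_v,
\]
by the preservation of formal degrees and by the Plancherel formula, respectively. For $v\mid\infty$, let $\tau_v$ be the algebraic representation of dimension $2k_v+3$. Put $\tau=\bigotimes_v\tau_v$ and $K'=\prod_vK_v'$.

Let $\Gamma_j$ be the arithmetic groups attached to the components of $G'(F)\backslash G'(\A)/K'$. Their covolumes add up to $2D^{3/2}/\vol K'$. By the Jacquet--Langlands correspondence and the Eichler--Shimura isomorphism, the number to be bounded is at most $\sum_j\dim H^i(\Gamma_j,\tau^\vee)$, where $i\in\{0,1\}$ is the number of split real places.

If $i=0$, then $\Gamma_j$ is a finite subgroup of $SO(3)$. An element of order $l$ forces $2\cos(2\pi/l)\in F$, and hence $l\leq8n^2$. So $|\Gamma_j|\leq Cn^2$. If $i=1$, then $\Gamma_j$ is a Fuchsian lattice, and its number of generators is at most $C$ times its coarea. In both cases $\dim H^i(\Gamma_j,\tau^\vee)$ is at most $Cn^2(4\pi^2)^{-n}\dim\tau$ times the covolume of $\Gamma_j$. Summing over $j$ proves the lemma.
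\end{proof}

\begin{prop}\label{prop:globalP}
Let $n'$ be the number of non-compact factors of $G_\infty$. Then
\[
h(G,\sP;K,E)\leq C^{1+n'}n^2\Bigl(\frac3{4\pi^2}\Bigr)^nD^{3/2}(\dim E)^{1/3}\prod_{v\nmid\infty}\beta(J_v).
\]
\end{prop}

\begin{proof}
Twisting by a character of the spinor norm does not change the restriction of a form to $\tG(\A)$. So only the parameters $\mu\boxplus[2]$ are needed. By Proposition~\ref{prop:classP},
\[
h(G,\sP;K,E)\leq2\sum_\mu\prod_{v\mid\infty}\dim H^*(\Pi(\mu_v)\otimes E_v)\cdot\dim\Bigl(\bigotimes_{v\nmid\infty}\Pi(\mu_v)\Bigr)^{\tK}.
\]
Each archimedean factor is at most $C$, and it is at most $1$ at a compact place. Compare infinitesimal characters. The factor at $v$ vanishes unless $E_v$ has highest weight $(k_v,0)$ and $\mu_v$ is the discrete series of weight $2k_v+4$. In that case
\[
\dim E_v=\tfrac16(k_v+1)(k_v+2)(2k_v+3)\geq\bigl((2k_v+3)/3\bigr)^3 .
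\]
By \eqref{eq:unram}, only those $\mu$ that are unramified outside $\Sigma$ contribute, and the last factor is then $\dim(\bigotimes_{v\in\Sigma}\Pi(\mu_v))^{\tK_\Sigma}$. This function is constant on products of cells, since unramified twists of $\chi$ do not change the restriction of $\chi\rtimes\mathbf 1$ to a compact subgroup. So Lemma~\ref{lem:cells} bounds the sum over $\mu$ by a Plancherel integral, with a factor $\zeta_v(2)=\beta(J_v)$ for each $v\notin\Sigma$. Lemma~\ref{lem:devissage} and Theorem~\ref{thm:localP} bound this integral.
\end{proof}

Since $\prod_{v\nmid\infty}|2|_v^{-1}=2^n$, we have $\prod_v\beta(J_v)\leq C^NI^{1/2}$. Lemma~\ref{lem:volume}(2) now gives
\[
h(G,\sP;K,E)\leq C^N(\dim E)^{1/3}\VV^{1/2}.
\]
By Lemma~\ref{lem:volume}(3), this is the first bound of Theorem~\ref{thm:main}.

\subsection{Bounds for $\sQ$}

\begin{prop}\label{prop:globalQ}
With $x=\log R$, we have $h(G,\sQ;K,E)\leq C^Nx^nD^{3/2}I^{2/5}$.
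\end{prop}

\begin{proof}
We sum the contributions of the pairs $(\xi,\vartheta)$ in Proposition~\ref{prop:classQ}.

Let $v$ be real. If $L_v$ is split, then $\omega_\xi[\vartheta]$ has infinitesimal character $(it,1)$ at $v$, in the coordinates of $Sp_4$, with $t$ real. This is not regular integral. So only CM fields $L$ contribute. For $\vartheta_v(z)=z^l$ the infinitesimal character is $(l,1)$. Thus $E$ leaves at most $2^n$ choices for $\vartheta_\infty$, and each gives archimedean cohomology of dimension at most $C^n$.

Let $v\notin\Sigma$ be finite. If $L_v$ is split, then $\dim\Omega_\xi^{J_v}=1$, since $J_v$ is transitive on $\Delta$. Otherwise $\omega_\xi$ is realized on functions on $V_2^2$, where $V_2$ is the anisotropic binary quadratic space attached to $\xi$. Let $M\subset V_2$ be the lattice of vectors of integral norm. A $J_v$-fixed function and its Fourier transform are both supported on $M^2$. Hence $\dim\Omega_\xi^{J_v}\leq1$, with equality only if $M$ is self-dual. This forces $L_v$ to be unramified and determines $V_2$.

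There are at most $2^{|\Sigma|}h^+$ CM extensions $L$ unramified at the finite places outside $\Sigma$. Fix one of them, with a generator $\xi_0\in\DD_0$. By the Skolem--Noether theorem, every class with field $L$ contains an element $a\xi_0$, where $a\in F^\times$ matters only modulo norms from $L$. We have just seen that the local class of $a$ is determined at all finite $v\notin\Sigma$. By Hasse's norm theorem there are at most $2^N$ choices. So, by \eqref{eq:class}, at most $C^ND$ classes $\xi$ contribute.

Fix $\xi$. Let $\mathfrak D$ be the norm of the discriminant of $L/F$, and let $h^-$ be the relative class number. Since $L^1\cong L^\times/F^\times$, at most $2h^-$ characters $\vartheta$ have a given restriction to the maximal compact subgroup of $L^1(\A)$. By Lemma~\ref{lem:devissage} and Theorem~\ref{thm:localQ}, the contribution of $\xi$ is therefore at most
\[
C^nh^-\dim\Bigl(\bigotimes_{v\in\Sigma}\Omega_{\xi,v}\Bigr)^{\tK_\Sigma}\leq C^Nh^-\,\mathfrak D^{-1/2}I^{2/5}.
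\]
The class number formula gives $h^-\leq C^n(D\mathfrak D)^{1/2}L(1,\eta)$, where $\eta$ is the character of $L/F$. The convexity bound \cite{Rad59} gives
\[
L(1,\eta)\leq C^n\zeta(1+\delta)^n(D\mathfrak D)^{\delta/2},\qquad 0<\delta\leq1/2 .
\]
We have $\mathfrak D\leq4^n\prod_{v\in\Sigma}q_v$, so $\log(D\mathfrak D)\leq Cnx$ by Lemmas~\ref{lem:bad} and~\ref{lem:volume}. Taking $\delta=1/x$ gives $L(1,\eta)\leq(Cx)^n$, and the proposition follows.
\end{proof}

Now $D^{3/2}I^{2/5}\leq(D^4I)^{2/5}$ and $x^n\leq\exp(Cnx/\log x)$. So Lemma~\ref{lem:volume} gives the second bound of Theorem~\ref{thm:main}.

\subsection{Bounds on Betti numbers}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:betti}}]
Square-integrable harmonic forms are computed by the $(\mathfrak g,K_\infty^+)$-cohomology of the discrete spectrum. The degree $d$ is not the middle degree, so the generic shapes do not contribute. The shape $\sF$ restricts to the constant functions on $Y(K)$ and contributes at most $1$. Theorem~\ref{thm:main} bounds the other shapes.
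\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:gromov}}]
For $F=\Q$ this follows from Corollary~\ref{cor:betti}. Otherwise $V$ is anisotropic. By \cite{BMM17}, the space $H^1(X(K),\mathbb C)$ is then spanned by theta lifts of cusp forms of weight $5/2$ on $Mp_2$, and these have shape $\sP$. So Proposition~\ref{prop:globalP}, with $n'=1$, bounds $b_1=b_1(K)$.

We combine this bound with Lemmas~\ref{lem:small} and~\ref{lem:volume}(1), and with \eqref{eq:class} for $s=31/30$. Note that
\[
\log\frac3{4\pi^2}+\frac35\Bigl(\log\frac1\kappa-0.46\Bigr)+\frac12\log2<3.04,
\]
where the last term accounts for the factors $|2|_v^{-1/2}$. We obtain
\begin{equation}\label{eq:budget}
\log\bigl(b_1/\VV^{3/5}\bigr)\leq C+2\log n+3.04\,n-1.19\log D+\sum_{v\nmid\infty}\ell_v .
\end{equation}
Here $\ell_v=1.6\log\zeta_v(s)$ for $v\notin\Sigma'$, and $\ell_v=\ell(q_v)$ for $v\in\Sigma'$, where
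\begin{align*}
\ell(q)&=\log\Bigl(c_q\sqrt2\,(2q^{-2})^{1/10}\,2^{3/5}(1-1/q)^{-3/5}\Bigr)\\
&=1.2\log2-0.2\log q+\tfrac12\log(1+8/q)-2.1\log(1-1/q).
\end{align*}
We have $\ell(q)<0$ for large $q$, and each value of $q_v$ occurs at most $n$ times. So we can fix an absolute $X$ with $\sum_{q_v>X}\ell_v\leq0.01n$. By \eqref{eq:odlyzko},
\[
1.19\log D\geq4.87\,n+4.75\sum_{q_v\leq X}\frac{\log q_v}{q_v}-C .
\]
For $v\notin\Sigma'$ we have $\ell_v\leq1.6/(q_v-1)\leq4.75(\log q_v)/q_v$. For $v\in\Sigma'$, consider $\ell'(q)=\ell(q)-4.75(\log q)/q$. Direct evaluation gives
\[
\ell'(2)<1.31,\qquad\ell'(3)<0.38,\qquad\ell'(4)<0.07,\qquad\ell'(q)<0\ \text{ for }q=5,7,8,9 .
\]
For $q\geq11$,
\[
q\,\ell'(q)\leq(0.832q-0.2q\log q)+6.31-4.75\log q\leq4.72+6.31-11.38<0 .
\]
At most $n$ places lie over each of $2$ and $3$. Hence the right side of \eqref{eq:budget} is at most
\[
C+2\log n+(3.04+1.31+0.38+0.01-4.87)\,n=C+2\log n-0.13\,n,
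\]
which is bounded above.
\end{proof}

\section{Lower bounds}\label{s:lower}

In this section we show that the exponents in Theorem~\ref{thm:main} are optimal, and we prove Theorem~\ref{thm:counter}. We assume that $n$ is even. There is then a Gross inner form $G$ with $G_\infty\cong SO(4,1)\times SO(5)^{n-1}$ \cite[\S2.2]{EGG}, and it is anisotropic.

We use Ta\"ibi's multiplicity formula \cite{Tai19} for $G$. It says that a member of a global cohomological packet is automorphic exactly when its character on the global component group equals Arthur's sign character. The component group has order $2$ for $\sP$ and is trivial for $\sQ$. For trivial $E$, the archimedean packets of both shapes are non-empty and consist of cohomological representations. For $\sP$, the packet of $SO(4,1)$ is a single representation, which has cohomology in degree $1$ \cite[\S5.2]{EGG}.

\subsection{Lower bounds for $\sP$ and $\sQ$}

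Suppose that $k$ is unramified of degree at most $2$ over $\Q_p$, with $p$ larger than an absolute constant $p_0\geq3$. By Ferrari's theorem \cite{Fer07} (see \cite[\S7.4]{EGG}), the idempotent of the first principal congruence subgroup $K(\varpi)$ of the split group $G(k)$ transfers to
\[
q^{-2}\,|G(\mathbb F_q)|/|H(\mathbb F_q)|=q^2+1
\]
times the corresponding idempotent of $H(k)$. Let $K'(\varpi)$ be the first principal congruence subgroup of $PGL_2(k)$. By \eqref{eq:ecr},
\begin{equation}\label{eq:ferrari}
\dim\Pi(\mu)^{K(\varpi)}=(q^2+1)\dim\mu^{K'(\varpi)} .
\end{equation}

\begin{prop}\label{prop:lowerP}
Let $u$ be a place over $3$, and let $\Sigma_0$ be a non-empty finite set of places of residue characteristic larger than $p_0$. Suppose that all of these places are unramified and of degree at most $2$ over $\Q$. Then there is a conjugate $K$ of a principal congruence subgroup such that $X(K)$ is a closed manifold,
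\[
\VV\leq C^nD^5\prod_{v\in\Sigma_0}\frac{q_v^{10}}2,
\]
and the part of $H^1(X(K),\mathbb C)$ of shape $\sP$ has dimension at least $C^{-n}\prod_{v\in\Sigma_0}q_v^5$.
\end{prop}

\begin{proof}
There are two possibilities for $F_u$. For each, fix a cuspidal representation $\tau_u$ of $PGL_2(\mathbb F_{q_u})$, and let $\sigma$ be the supercuspidal representation compactly induced from it. The packet $\Pi(\sigma)$ has two members, which give the two characters of the global component group. Fix a principal congruence subgroup $K_u$ under which both have fixed vectors. Let $K_v=K(\varpi_v)$ for $v\in\Sigma_0$, let $K_v$ be hyperspecial at the remaining places, and put $K=\prod_vK_v$.

For $v\in\Sigma_0$ the group $K_v$ is torsion-free, so all the spaces $X(gKg^{-1})$ are manifolds. The preimage of $K_v$ in $Sp_4(F_v)$ is the product of $\{\pm1\}$ and the first congruence subgroup, and it has volume $2q_v^{-10}$. Lemma~\ref{lem:volume}(1) gives the bound on $\VV$ for every conjugate of $K$.

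Consider the cuspidal representations $\mu$ of parallel weight $4$ that are unramified outside $\Sigma_0\cup\{u\}$ and satisfy $\mu_u\cong\sigma$. Transfer them to the totally definite form of $PGL_2$ that splits at all finite places. Let $K'$ be equal to $K'(\varpi_v)$ at $v\in\Sigma_0$ and to $PGL_2(\OO_v)$ elsewhere. All stabilizers at level $K'$ are trivial, so the mass formula gives
\[
\sum_\mu\prod_{v\in\Sigma_0}\dim\mu_v^{K'(\varpi_v)}=3^n\dim\tau_u\cdot\frac{2D^{3/2}}{(4\pi^2)^n\vol K'}\geq C^{-n}\prod_{v\in\Sigma_0}q_v^3 .
\]
For each such $\mu$, and each choice of packet members at the places of $\Sigma_0$, one of the two members at $u$ gives an automorphic representation. By \eqref{eq:ferrari}, the parameters $\mu\boxplus[2]$ therefore contribute at least $C^{-n}\prod_{v\in\Sigma_0}q_v^5$ to the first Betti number of $G(F)\backslash G(\A)/KK_\infty^+$.

The components of this space form a finite abelian group. Its characters are quadratic Hecke characters $\chi$ composed with the spinor norm. Twisting by $\chi$ preserves the level and the cohomology, and it changes the parameter to $(\mu\otimes\chi)\boxplus\chi[2]$. Different $\chi$ thus give independent classes. So our lower bound holds for the average over the components, and hence for one of them.
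\end{proof}

Take $F=\Q(\sqrt5)$, and let $\Sigma_0$ be a single place of growing norm. This shows that the exponent $1/2$ in Theorem~\ref{thm:main} is optimal. The next proposition completes the proof of that theorem.

\begin{prop}
For fixed $G$ as above, there are subgroups $K$ with $\VV\to\infty$ and $h(G,\sQ;K,\mathbb C)\geq\VV^{2/5}/C_G$.
\end{prop}

\begin{proof}
Fix a CM extension $L$ and a character $\theta_0$ of $\A_L^\times/L^\times\A^\times$ equal to $z/\bar z$ at every infinite place. Let $\mathfrak p$ be a prime of large norm $q$ that splits in $L$. The ring class group of conductor $\mathfrak p$ has at least $q/C_G$ characters $\alpha$. Each parameter $(\mathrm{Ind}_L^F\theta_0\alpha)[2]$ has infinitesimal character $(\frac32,\frac12)$, so it is cohomological for trivial $E$. Every member of its packet is automorphic, and different $\alpha$ give different parameters.

At a place split in $L$, the local packet is induced from a character of the Klingen parabolic \cite{Sch20}. At a non-split place there are at most two possibilities for $\alpha_v$. Hence each packet has a member with fixed vectors under a compact open subgroup away from $\mathfrak p$ whose level is independent of $\alpha$ and $\mathfrak p$. At $\mathfrak p$, the space of $K(\varpi_{\mathfrak p})$-fixed vectors has dimension at least $q^3$. The total contribution to cohomology is therefore at least $q^4/C_G$. The number of components is bounded, and each has volume comparable to $q^{10}$.
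\end{proof}

\subsection{Towers of number fields}

The following lemma is an instance of the method of \cite{HMR21}.

\begin{lem}\label{lem:tower}
Let $t$ be large and $m=\lfloor t^2/8\rfloor$. Let $p_1,\dots,p_m$ be the first $m$ primes larger than $p_0$ that are congruent to $3$ modulo $4$. There are totally real fields $F$ of arbitrarily large even degree $n$, with $\log D\leq Cnt\log t$, in which $3,p_1,\dots,p_m$ are unramified and have residue degrees at most $2$.
\end{lem}

\begin{proof}
Let $l_1,\dots,l_t$ be the first $t$ primes congruent to $1$ modulo $4$. Let $\mathcal G$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside these primes. It has generator rank $t$ and at most $t+1$ relations \cite[Chapter~11]{Koc02}. Impose the relations $\mathrm{Frob}_p^2=1$ for $p=3,p_1,\dots,p_m$. They lie in the Frattini subgroup, so the quotient still has generator rank $t$. It has at most $t+m+2<t^2/4$ relations, so it is infinite by the Golod--Shafarevich theorem. Its non-trivial finite quotients give the fields $F$. All ramification is tame, so $D^{1/n}\leq l_1\cdots l_t$.
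\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:counter}}]
Fix a large $t$, and let $F$ run over the fields of Lemma~\ref{lem:tower}. Apply Proposition~\ref{prop:lowerP}, with $\Sigma_0$ the set of all places over $p_1,\dots,p_m$. Then $mn/2\leq|\Sigma_0|\leq mn$. Since $m=\lfloor t^2/8\rfloor$ and $t$ is large,
\[
\log\frac{b_1(K)^2}{\VV}\geq\frac{mn}2\log2-5\log D-Cn\geq\frac{mn}4 .
\]
We have $\prod_{v\in\Sigma_0}q_v=(p_1\cdots p_m)^n$. So Lemma~\ref{lem:volume} and the prime number theorem in progressions give
\[
C^{-1}nm\log m\leq\log\VV\leq Cnm\log m .
\]
Thus $\VV\to\infty$ as $n\to\infty$, while $R$ stays bounded. For $t$ large enough we also have $R\geq R_0$ and $\log\log R\geq\log m$. Hence $\varepsilon\log\VV\leq Cnm$, and
\[
b_1(K)\geq\VV^{1/2}e^{mn/8}\geq\VV^{\frac12+c\varepsilon}
\]
with an absolute constant $c>0$.
\end{proof}

\end{document}
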